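\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EEE}{\mathcal E}
\newcommand{\RRR}{\mathcal R}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\LCr}{\Lambda_{\mathrm{Cr}}}
\newcommand{\LSi}{\Lambda_{\mathrm{Si}}}
\newcommand{\Lb}{\Lambda^{\flat}}

\begin{document}

\title[The equation $A^4+hB^4=C^4+hD^4$]{On the solvability of $A^4+hB^4=C^4+hD^4$\\ for almost all integers $h$}
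\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all integers $h$ outside a set of density zero, the rational points of the quartic surface $A^4+hB^4=C^4+hD^4$ are dense in the Zariski topology and in the real topology. In particular, Choudhry's conjecture that this equation has a non-trivial solution holds for almost all $h$, and also for almost all primes $h$.
\end{abstract}

\maketitle

\section{Introduction}
The Diophantine equation
\begin{equation}\label{eq:main}
A^4+hB^4=C^4+hD^4
\end{equation}
goes back to Euler, who solved it for $h=1$. For a non-zero rational number $h$, its solutions are the rational points of the $K3$ surface
$$
X_h\colon\quad x_1^4-x_2^4=h\,(x_3^4-x_4^4)
$$
in $\PP^3$, which is a twist of the Fermat quartic. This surface contains $48$ lines over $\overline{\Q}$, among them the four rational lines $x_1=\pm x_2$, $x_3=\pm x_4$. A solution is called \emph{trivial} if it lies on one of the $48$ lines. We show that non-trivial solutions exist for almost all integers $h$.

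Choudhry~\cite{Ch95} found non-trivial solutions for $75$ values of $h\le 101$, and suggested that they exist for every positive integer $h$. This conjecture has been verified for $h<1000$ (see~\cite{Ch16}), and Tomita~\cite{To} restates it with much larger tables. Parametric solutions are known when $h$ has one of various special shapes~\cite{Ch16, Ro}. To our knowledge, the conjecture was not known for any set of integers of positive density. By a theorem of Logan, McKinnon and van Luijk, one sufficiently general solution produces many more.

\begin{theorem}[{\cite[Theorem 1.1]{LMvL}}]\label{thm:LMvL}
Let $X$ be a smooth diagonal quartic surface over $\Q$ such that the product of its four coefficients is a square. Suppose that $X$ has a rational point outside the coordinate planes and the $48$ lines. Then $X(\Q)$ is dense in $X$ for the Zariski topology, and in $X(\R)$ for the real topology.
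\end{theorem}

We say that $h$ is \emph{good} if $X_h(\Q)$ is dense in both of these senses. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the number of positive integers $h\le H$ that are not good is
$$
O\bigl(H\exp(-(\log H)^c)\bigr).
$$
For every other $h\le H$, the equation~\eqref{eq:main} has infinitely many non-trivial primitive integer solutions.
\end{theorem}

The bound saves every power of $\log H$. Hence almost all primes are good as well.

The proof rests on an explicit criterion. Let $u$ and $v$ be coprime positive integers with $8\mid v$. We put
\begin{align*}
U&:=\{\,p \text{ prime} \;:\; p\mid u,\ p\equiv 1 \bmod 4\,\},\\
V&:=\{2\}\cup\{\,\ell \text{ prime} \;:\; \ell\mid v,\ \ell\equiv 1 \bmod 4\,\}.
\end{align*}
Let $M(u,v)=(m_{p\ell})_{p\in U,\,\ell\in V}$ be the matrix over $\F_2$ given by $(-1)^{m_{p\ell}}=\leg{\ell}{p}$.

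\begin{definition}
A pair $(u,v)$ of coprime positive integers with $8\mid v$ is \emph{admissible} if $M(u,v)$ is an invertible square matrix.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $(u,v)$ be an admissible pair such that $u+v$ and $|u-v|$ are primes. Then the elliptic curve
$$
E_{u,v}\colon\quad y^2=x(x-u^2)(x-v^2)
$$
has rank $1$ over $\Q$, and $u/v$ is good.
\end{theorem}

The surface $X_h$ depends only on the class of $h$ modulo fourth powers, and we use this freedom twice. First we insert fourth powers of small primes $\ell\equiv 1\bmod 4$ to reach an admissible pair $(u,w)$. Then we replace $w$ by $wr^4$, where $r\equiv 3\bmod 4$ is a prime. The second step does not change the matrix, and for almost all $u$ we can choose $r$ so that $u+wr^4$ and $u-wr^4$ are both prime.

\begin{remark}
We do not prove the conjecture for every $h$. For a fixed non-square $h$, our method reduces it to a case of Schinzel's Hypothesis H. See Remark~\ref{rem:H}.
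\end{remark}

Controlling a Selmer group in a pencil of genus one curves through prime values and auxiliary primes is the method of Swinnerton-Dyer; see~\cite{CSS}. In~\cite{SD} he applied it to the Hasse principle for certain diagonal quartic surfaces, assuming Hypothesis H and the finiteness of Tate--Shafarevich groups. In place of the finiteness we use the $2$-converse theorem of the recent preprint~\cite{OA}. It enters only in the last step of the proof of Theorem~\ref{thm:criterion}. In place of Hypothesis H we use an averaged version of it, an idea applied to rational points by Skorobogatov and Sofos~\cite{SS}. Descent has been combined with additive combinatorics by Koymans and Pagano~\cite{KP}. The averaged statement that we need is of the type studied by Tao and Ziegler~\cite{TZ}. We deduce it from~\cite{KKL, Le, TT} along the lines of Matthiesen, Ter\"av\"ainen and Wang~\cite{MTW}. Here $r$ must be prime, and $w$ must be allowed to exceed every fixed power of $\log u$, because the number of auxiliary primes grows with $u$.

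Section~\ref{sec:prelim} states the results that we quote. In Section~\ref{sec:surface}, we find on $X_{u/v}$ a curve isogenous to $E_{u,v}$. In Section~\ref{sec:curve}, we compute the $2$-Selmer group of $E_{u,v}$ and prove Theorem~\ref{thm:criterion}. In Section~\ref{sec:pairs}, we construct the required pairs and prove Theorem~\ref{thm:main}.

\section{Preliminaries on Selmer groups and Gowers norms}\label{sec:prelim}
Let $E$ be the elliptic curve $y^2=(x-e_0)(x-e_1)(x-e_2)$, where $e_0,e_1,e_2$ are distinct integers. For a field $K\supset\Q$, we identify $H^1(K,E[2])$ with the group of triples $(b_0,b_1,b_2)$ in $K^\times/K^{\times2}$ whose product is $1$. The Kummer map sends a point $(x,y)$ with $y\ne0$ to
$$
(x-e_0,\;x-e_1,\;x-e_2).
$$
At a point of order $2$, the vanishing entry is replaced by the product of the other two. Let $L_p$ be the image of $E(\Q_p)$. Its order is $2$ for $p=\infty$, is $8$ for $p=2$, and is $4$ otherwise. Every element of $L_p$ comes from a point with $y\neq0$, because $2E(\Q_p)$ is open. If $p$ is odd and the $e_i$ are distinct modulo $p$, then $L_p$ is the group of \emph{unramified} triples, that is, of those whose entries have even valuation. The group $\Sel_2(E)$ consists of the triples over $\Q$ that lie in every $L_p$. See~\cite[Chapter X]{Si}.

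Since the Cassels pairing~\cite{Ca} is alternating, we have
\begin{equation}\label{eq:Cassels}
\dim_{\F_2}\Sel_2(E)-2=\operatorname{corank}\Sel_{2^\infty}(E)+2k
\quad\text{for some integer $k\ge0$.}
\end{equation}

\begin{theorem}[\cite{OA}]\label{thm:converse}
Let $E$ be an elliptic curve over $\Q$ with a rational point of order $2$. If the corank of $\Sel_{2^\infty}(E)$ is $0$ or $1$, then the rank of $E(\Q)$ is equal to this corank.
\end{theorem}

We turn to the analytic results. We put $[N]:=\{1,\dots,N\}$. For $s\ge2$ and a finitely supported function $f\colon\Z\to\R$, the Gowers norms are defined by
$$
\|f\|_{s}^{2^s}:=\sum_{n\in\Z,\;k\in\Z^s}\;\prod_{\omega\in\{0,1\}^s}f(n+\omega\cdot k),
\qquad
\|f\|_{U^s[N]}:=\frac{\|f1_{[N]}\|_s}{\|1_{[N]}\|_s}.
$$
The next statement is a theorem of Kravitz, Kuca and Leng, specialized to the polynomials $\pm wz^4$.

\begin{theorem}[{\cite[Theorem 1.6]{KKL}}]\label{thm:KKL}
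There exist an integer $t\ge2$ and a constant $C_0$ with the following property. Let $N,K,w$ be positive integers and let $\delta>0$ satisfy $C_0\delta^{-C_0}\le K\le (N/w)^{1/4}$. Let $f_0,f_1,f_2\colon\Z\to[-1,1]$ be supported on $[N]$, and suppose that
$$
\Bigl|\sum_{r\in[K]}\sum_{n}f_0(n)f_1(n+wr^4)f_2(n-wr^4)\Bigr|\ge\delta NK.
$$
Then, for each $j$, there exist arithmetic progressions $I_1,\dots,I_t$, each with at least $K^4$ terms, such that
\begin{equation}\label{eq:box}
\sum_{n\in\Z,\;k\in\Z^t}\mu_1(k_1)\cdots\mu_t(k_t)\prod_{\omega\in\{0,1\}^t}f_j(n+\omega\cdot k)\;\ge\; C_0^{-1}\delta^{C_0}N.
\end{equation}
Here $\mu_i$ is the distribution of the difference of two independent uniform elements of $I_i$.
\end{theorem}

Let $\Lambda$ be the von Mangoldt function. For large $N$, we put $Q:=\exp((\log N)^{1/10})$, and denote by $P$ the product of the primes less than $Q$. Following~\cite[Definition 2.1]{TT}, the Cram\'er model and the Siegel model are
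$$
\LCr(n):=\frac{P}{\varphi(P)}\,1_{\gcd(n,P)=1},
\qquad
\LSi(n):=\LCr(n)\bigl(1-\chi(n)n^{\sigma-1}\bigr).
$$
Here $\sigma$ is the Siegel zero of level $Q$, and $\chi$ is the corresponding real primitive character, of conductor $q_0<Q$. If there is no such zero, then $\LSi:=\LCr$. All three functions are $O(\log N)$ on $[N]$. We have the classical bound $1-\sigma\gg1/q_0$; see~\cite[Chapter 14]{Da}.

\begin{theorem}\label{thm:Gowers}
For each $s\ge2$, there exists $c_s\in(0,1/10]$ such that the following hold.

{\rm (1)} $\|\Lambda-\LSi\|_{U^s[N]}\ll\exp(-(\log N)^{c_s})$.

{\rm (2)} $\|\LSi-\LCr\|_{U^s[N]}\ll q_0^{-c_s}$, if the Siegel zero exists.
\end{theorem}

Part (1) is due to Leng~\cite{Le}, and relies on the inverse theorem of Leng, Sah and Sawhney~\cite{LSS}. Part (2) is due to Tao and Ter\"av\"ainen~\cite[Theorem 2.5]{TT}.

\section{The quartic surface $X_h$}\label{sec:surface}
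Rescaling $x_3$ and $x_4$ gives an isomorphism $X_h\cong X_{hk^4}$ for every $k\in\Q^\times$. Hence $h$ is good if and only if $hk^4$ is good. The curve in the next proof is a fiber of the classical genus one pencil on $X_h$ obtained by factoring both sides of its equation.

\begin{proposition}\label{prop:curve}
Let $u$ and $v$ be distinct positive integers. If $E_{u,v}(\Q)$ is infinite, then $u/v$ is good.
\end{proposition}

\begin{proof}
Let $\Gamma\subset\PP^3$ be the curve defined by
$$
x_1^2+x_2^2=x_3^2+x_4^2,\qquad v\,(x_1^2-x_2^2)=u\,(x_3^2-x_4^2).
$$
Multiplying the two equations, we see that $\Gamma\subset X_{u/v}$. The coefficient vectors $(1,v)$, $(1,-v)$, $(-1,-u)$, $(-1,u)$ of $x_1^2,\dots,x_4^2$ are pairwise linearly independent. Hence $\Gamma$ is a smooth curve of genus one. It has the rational point $(1:1:1:1)$.

We put $z:=x_3^2-x_4^2$ and $x:=v^2(x_3^2+x_4^2)^2/z^2$. On $\Gamma$, we have
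$$
x-u^2=\Bigl(\frac{2vx_1x_2}{z}\Bigr)^2,\qquad
x-v^2=\Bigl(\frac{2vx_3x_4}{z}\Bigr)^2.
$$
Therefore $x$ and $y:=4v^3x_1x_2x_3x_4(x_3^2+x_4^2)/z^3$ define a non-constant morphism $\Gamma\to E_{u,v}$ over $\Q$. Thus $\Gamma$ is an elliptic curve isogenous to $E_{u,v}$ over $\Q$, and $\Gamma(\Q)$ is infinite. Only finitely many points of $\Gamma$ lie on the coordinate planes or on the $48$ lines. The product of the coefficients of $X_h$ is $h^2$, so Theorem~\ref{thm:LMvL} applies.
\end{proof}

\section{The elliptic curve $E_{u,v}$}\label{sec:curve}
In this section, $(u,v)$ satisfies the hypotheses of Theorem~\ref{thm:criterion}. We put
$$
q_1:=u+v,\qquad q_2:=|u-v|.
$$
These are distinct odd primes that do not divide $uv$. We take $(e_0,e_1,e_2)=(0,u^2,v^2)$, and write $a\sim b$ if $a/b$ is a square in the local field under consideration. The image of $E_{u,v}[2]$ under the Kummer map is the group $T$ of order $4$ generated by
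$$
(1,-1,-1)\quad\text{and}\quad(1,\,q_1q_2,\,q_1q_2).
$$

\begin{lemma}\label{lem:local}
The groups $L_p$ for $E_{u,v}$ are as follows.
\begin{itemize}
\item[(a)] $L_\infty$ is generated by $(1,-1,-1)$.
\item[(b)] If $p\in U$, then $L_p$ is defined by $b_2\sim1$.
\item[(c)] If $p\in V$ is odd, then $L_p$ is defined by $b_1\sim1$.
\item[(d)] If $p\in\{q_1,q_2\}$, then $L_p$ is defined by $b_0\sim1$.
\item[(e)] For every other odd prime $p$, the group $L_p$ consists of the unramified triples.
\item[(f)] $L_2$ consists of the triples $(a,\varepsilon,\varepsilon a)$ with $a\in\{1,2,5,10\}$ and $\varepsilon=\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear. In (b)--(e), the group described has order $4$, so it suffices to show that it contains $L_p$. Let $p$ be odd, and let $(x,y)$ be a point over $\Q_p$ with $y\ne0$. If $x\notin\Z_p$, then $x\sim x-u^2\sim x-v^2$, and the triple is trivial. We therefore assume that $x\in\Z_p$.

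(b) If $x$ is a unit, then $x-u^2\sim x$, and hence $x-v^2\sim1$. Otherwise we have $x-v^2\sim-1\sim1$. Part (c) follows by exchanging $u$ and $v$.

(d) We have $u^2\equiv v^2\not\equiv0 \bmod p$. If $x\equiv u^2\bmod p$, then $x\sim1$. Otherwise $x-u^2\sim x-v^2$, and again $x\sim1$.

(e) This is standard if $p\nmid uv$. By symmetry, it remains to consider $p\mid u$ with $p\equiv3\bmod4$. If $x$ is a unit, then the triple is $(x,x,1)$, which is unramified. Suppose that $p\mid x$. Then $x-v^2\sim-1$, and hence $x-u^2\sim-x$. It is enough to show that $\operatorname{ord}_p x$ is even. If $\operatorname{ord}_p x<\operatorname{ord}_p u^2$, then $x-u^2\sim x$, which is impossible because $-1\not\sim1$. If $\operatorname{ord}_p x>\operatorname{ord}_p u^2$, then $x-u^2\sim-1$, and hence $x\sim1$. In the remaining case, $\operatorname{ord}_p x=\operatorname{ord}_p u^2$ is even.

(f) Let $a\in\{2,5\}$, and put $x:=v^2/a$. Since $a-1$ is a square, we have $x-v^2\sim-a$. Since $8\mid v$ and $u$ is odd, we have $x-u^2\equiv-1\bmod8$. Hence $x$ is the abscissa of a point over $\Q_2$ with triple $(a,-1,-a)$. These two triples and $(1,-1,-1)$ generate the stated group, which has order $8$.
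\end{proof}

\begin{proposition}\label{prop:Selmer}
The group $\Sel_2(E_{u,v})$ has dimension $3$ over $\F_2$.
\end{proposition}

\begin{proof}
We represent square classes by square-free integers. Each class in $\Sel_2(E_{u,v})/T$ has a unique representative with $b_1>0$ and $q_2\nmid b_1$. By Lemma~\ref{lem:local}, this representative has the form
$$
(\alpha\beta,\;\alpha\gamma,\;\beta\gamma),
$$
where $\alpha$ is a product of distinct primes in $U$, $\beta$ is a product of distinct primes in $V$, and $\gamma\in\{1,q_1\}$.

Every triple of this form satisfies (a) and (e). The odd part of $\alpha\beta$ is congruent to $1$ modulo $4$, so (f) amounts to $\alpha\gamma\equiv\pm1\bmod8$. By quadratic reciprocity, the triple therefore belongs to the Selmer group if and only if the following equalities of Jacobi symbols hold:
\begin{align}
\leg{\beta}{p}&=\leg{p}{\gamma}\quad\text{for all $p\in U$},\label{eq:U}\\
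\leg{\ell}{\alpha}&=\leg{\ell}{\gamma}\quad\text{for all $\ell\in V$},\label{eq:V}\\
\leg{\alpha\beta}{q_1}&=\leg{\alpha\beta}{q_2}=1.\label{eq:q}
\end{align}
For fixed $\gamma$, the condition~\eqref{eq:U} is a linear system for the exponents of $\beta$ with matrix $M(u,v)$. The condition~\eqref{eq:V} is a linear system for the exponents of $\alpha$ with the transposed matrix. By admissibility, each has exactly one solution. For $\gamma=1$, we obtain the trivial triple.

It remains to verify~\eqref{eq:q} for the solution with $\gamma=q_1$. Multiplying~\eqref{eq:U} over $p\mid\alpha$ and~\eqref{eq:V} over $\ell\mid\beta$, we obtain
$$
\leg{\alpha}{q_1}=\leg{\beta}{\alpha}=\leg{\beta}{q_1}.
$$
Hence $\leg{\alpha\beta}{q_1}=1$. The number $q_1q_2=|u^2-v^2|$ is congruent to $\pm v^2$ modulo each $p\in U$, to $\pm u^2$ modulo each odd $\ell\in V$, and to $\pm1$ modulo $8$. It follows that $\leg{\alpha\beta}{q_1q_2}=1$, and~\eqref{eq:q} holds. Thus $\Sel_2(E_{u,v})/T$ has order $2$.
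\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Proposition~\ref{prop:Selmer} and~\eqref{eq:Cassels}, the corank of $\Sel_{2^\infty}(E_{u,v})$ is $1$. By Theorem~\ref{thm:converse}, the rank of $E_{u,v}(\Q)$ is $1$. Proposition~\ref{prop:curve} now shows that $u/v$ is good.
\end{proof}

\begin{remark}
The pair $(u,v)=(5,8)$ is admissible, and $(q_1,q_2)=(13,3)$. The solution of~\eqref{eq:U} and~\eqref{eq:V} with $\gamma=13$ is $(\alpha,\beta)=(5,2)$. The resulting triple $(10,65,26)$ is the image of the point $(90,390)$ of $E_{5,8}$. Hence $10=2^4\cdot5/8$ is good.
\end{remark}

\section{Construction of admissible pairs}\label{sec:pairs}
\subsection{Prime values of $u\pm wr^4$}
We first put Theorem~\ref{thm:KKL} in a form that allows us to restrict $r$ to an arbitrary set.

\begin{lemma}\label{lem:vN}
There exist an integer $s\ge2$ and a constant $C_1$ with the following property. Let $N,w$ be positive integers and let $0<\delta\le1/2$ satisfy $N\ge(w/\delta)^{C_1}$. Put $K:=\lfloor(N/w)^{1/4}\rfloor$. If $f_0,f_1,f_2\colon\Z\to[-1,1]$ are supported on $[N]$ and
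$$
\sum_{r\in[K]}\Bigl|\sum_nf_0(n)f_1(n+wr^4)f_2(n-wr^4)\Bigr|\ge\delta NK,
$$
then $\|f_j\|_{U^s[N]}\ge(\delta/w)^{C_1}$ for each $j$.
\end{lemma}

\begin{proof}
We first note that the left-hand side of~\eqref{eq:box} is at most $K^{-4t}\|f_j\|_t^{2^t}$. Indeed, we have $\mu_i(k)=\int_0^1\nu_i(\theta)\exp(2\pi\sqrt{-1}\,k\theta)\,d\theta$, where $\nu_i\ge0$ has integral $\mu_i(0)=1/|I_i|\le K^{-4}$. Writing $k_i=(n+k_i)-n$, we absorb the exponentials into the factors $f_j(n)$ and $f_j(n+k_i)$. The claim then follows from the Gowers--Cauchy--Schwarz inequality, since the Gowers norm of order $t\ge2$ is unchanged under multiplication by a linear phase.

Now put $\Delta_af(n):=f(n)f(n+a)$. The hypothesis and the Cauchy--Schwarz inequality give
$$
\sum_{|a|<N}\;\sum_{r\in[K]}\sum_n\Delta_af_0(n)\,\Delta_af_1(n+wr^4)\,\Delta_af_2(n-wr^4)\ge\delta^2N^2K.
$$
For each $a$, the inner double sum is at most $NK$. Hence it is at least $\delta^2NK/4$ for at least $\delta^2N/2$ values of $a$. If $C_1$ is large, then Theorem~\ref{thm:KKL} applies to these $a$. Since $K^4\ge N/(16w)$, it yields
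$$
\|\Delta_af_j\|_t^{2^t}\gg\delta^{2C_0}w^{-t}N^{t+1}.
$$
Summing over $a$, we obtain
$$
\|f_j\|_{t+1}^{2^{t+1}}=\sum_a\|\Delta_af_j\|_t^{2^t}\gg\delta^{2C_0+2}w^{-t}N^{t+2}.
$$
Since $\|1_{[N]}\|_{t+1}^{2^{t+1}}\ll N^{t+2}$, the lemma holds with $s=t+1$ and $C_1$ large enough.
\end{proof}

We fix this $s$, take $c_s$ from Theorem~\ref{thm:Gowers}, and put
$$
\kappa:=c_s/3,\qquad Z:=\exp((\log N)^{\kappa}).
$$
From now on $N$ is a sufficiently large integer, and all implied constants are absolute.

\begin{lemma}\label{lem:model}
There exist a function $\Lb\in\{\LCr,\LSi\}$ and a number $\lambda$ with $\exp(-2(\log N)^{2\kappa})\le\lambda\le1$ such that the following hold.

{\rm (1)} $\Lb(n)\ge\lambda$ for all $n\ge3$ prime to $P$.

{\rm (2)} $\|\Lambda-\Lb\|_{U^s[N]}<(\lambda/Z)^{5C_1}$.
\end{lemma}

\begin{proof}
Suppose first that there is no Siegel zero, or that $q_0>\exp((\log N)^{2\kappa})$. We take $\Lb=\LCr$ and $\lambda=1$. By Theorem~\ref{thm:Gowers}, the norm in (2) is $O(\exp(-c_s(\log N)^{2\kappa}))$, which is small enough.

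Otherwise, we take $\Lb=\LSi$ and $\lambda=\exp(-2(\log N)^{2\kappa})$. For $n\ge3$, we have $1-n^{\sigma-1}\gg1-\sigma\gg1/q_0$, which gives (1). The norm in (2) is $O(\exp(-(\log N)^{3\kappa}))$, which is again small enough.
\end{proof}

\begin{proposition}\label{prop:primes}
Let $w\le Z$ be an even positive integer. Let $\EEE_w$ be the set of integers $u\in(N/3,2N/3]$ with $15\mid u$ and $\gcd(u,w)=1$ for which there is no prime $r\equiv3\bmod4$ such that $u+wr^4$ and $u-wr^4$ are both prime. Then $|\EEE_w|\le N/Z^3$.
\end{proposition}

\begin{proof}
We put $Y:=(N/(4w))^{1/4}$. Let $\RRR$ be the set of primes $r\equiv3\bmod4$ in $(Y/2,Y]$. For $u\in\EEE_w$ and $r\in\RRR$, we have $r>Q$ and $N/12<u\pm wr^4<N$. We put
$$
\Sigma(f,g):=\sum_{u\in\EEE_w}\sum_{r\in\RRR}f(u+wr^4)\,g(u-wr^4).
$$
In each non-zero term of $\Sigma(\Lambda,\Lambda)$, one of $u\pm wr^4$ is a proper prime power. Hence
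\begin{equation}\label{eq:upper}
\Sigma(\Lambda,\Lambda)\ll N^{1/2}Y(\log N)^2.
\end{equation}

Next we bound $\Sigma(\Lb,\Lb)$ from below. Fix $u\in\EEE_w$. For a prime $p$, let $\rho(p)$ be the number of $r\in(\Z/p\Z)^\times$ with $w^2r^8\equiv u^2\bmod p$. We have $\rho(p)=0$ if $p\mid uw$, and in particular for $p=2,3,5$. For any other prime $p$, the number $p-1$ does not divide $8$, and so
\begin{equation}\label{eq:rho}
\rho(p)\le\gcd(8,p-1)\le\min\{8,(p-1)/2\}.
\end{equation}
We put $Y_0:=(\li Y-\li(Y/2))/2$. For $d\mid P$, define $\eta_d$ by
$$
|\{\,r\in\RRR\;:\;d\mid u^2-w^2r^8\,\}|=Y_0\prod_{p\mid d}\frac{\rho(p)}{p-1}+\eta_d.
$$
If $d$ is even, then $\eta_d=0$. If $d$ is odd, then $\eta_d$ is a sum of at most $\prod_{p\mid d}8$ error terms in the prime number theorem for reduced classes modulo $4d$. The Bombieri--Vinogradov theorem~\cite[Theorem 17.1]{IK} and the Cauchy--Schwarz inequality therefore give
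$$
\sum_{d\mid P,\;d\le Y^{1/3}}|\eta_d|\ll Y(\log N)^{-10}.
$$
By~\eqref{eq:rho}, this is a sieve problem of dimension at most $8$, uniformly in $u$ and $w$. Moreover $\log Y/\log Q\to\infty$. By the fundamental lemma~\cite[Lemma 6.3]{IK}, the number of $r\in\RRR$ such that $u^2-w^2r^8$ is prime to $P$ is
$$
(1+o(1))\,Y_0\prod_{p<Q}\Bigl(1-\frac{\rho(p)}{p-1}\Bigr)+O\Bigl(\frac{Y}{(\log N)^{10}}\Bigr)
\gg\frac{Y}{(\log N)(\log Q)^8}\ge\frac{Y}{(\log N)^2}.
$$
Since $\Lb\ge0$, Lemma~\ref{lem:model}\,(1) yields
\begin{equation}\label{eq:lower}
\Sigma(\Lb,\Lb)\gg\lambda^2\,|\EEE_w|\,Y(\log N)^{-2}.
\end{equation}

Finally, we have
$$
\Sigma(\Lb,\Lb)-\Sigma(\Lambda,\Lambda)=\Sigma(\Lb-\Lambda,\Lb)+\Sigma(\Lambda,\Lb-\Lambda).
$$
We apply Lemma~\ref{lem:vN} to the two terms on the right with $\delta:=(\lambda/Z)^4$. We take for $f_0$ the indicator function of $\EEE_w$. We take for $f_1,f_2$ the two arguments of $\Sigma$, restricted to $[N]$ and divided by a constant multiple of $\log N$. The condition $N\ge(w/\delta)^{C_1}$ holds, and $(\delta/w)^{C_1}\ge(\lambda/Z)^{5C_1}$. By Lemma~\ref{lem:model}\,(2), the conclusion of Lemma~\ref{lem:vN} fails for the function $\Lb-\Lambda$. Hence both terms are $O(\delta NY(\log N)^2)$. Combining this with~\eqref{eq:upper} and~\eqref{eq:lower}, we obtain
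$$
|\EEE_w|\ll\lambda^{-2}(\log N)^4\bigl(\delta N+N^{1/2}\bigr)\ll NZ^{-4}(\log N)^4.
$$
This is at most $N/Z^3$ for large $N$.
\end{proof}

\subsection{Auxiliary primes and the proof of Theorem~\ref{thm:main}}
For an odd positive integer $u$ and a real number $L\ge 1$, we consider the following condition, in which $U$ is the set attached to $u$ in the Introduction.
\begin{itemize}
\item[$(*)$] For each product $d>1$ of distinct primes in $U$, there is a prime $\ell\le L$ such that $\ell\equiv1\bmod4$, $\ell\nmid u$ and $\leg{\ell}{d}=-1$.
\end{itemize}

\begin{lemma}\label{lem:complete}
Let $u$ be an odd positive multiple of $5$ that satisfies $(*)$. Then there is a positive integer $m\le L^{|U|}$ such that $(u,2^jm^4)$ is admissible for every $j\ge3$.
\end{lemma}

\begin{proof}
To a prime $\ell\nmid u$ we attach the vector in $\F_2^U$ that records the symbols $\leg{\ell}{p}$ for $p\in U$. The vector of $\ell_1:=2$ is non-zero, because $5\in U$. Suppose that $\ell_1,\dots,\ell_k$ have linearly independent vectors, and that $k<|U|$. Some non-zero linear form vanishes on these vectors. In other words, there is a product $d>1$ of distinct primes in $U$ with $\leg{\ell_i}{d}=1$ for all $i\le k$. The prime $\ell_{k+1}$ given by $(*)$ for this $d$ has its vector outside their span. We continue until $k=|U|$, and put $m:=\ell_2\cdots\ell_{|U|}$.
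\end{proof}

\begin{lemma}\label{lem:small}
Put $R:=(\log N)^{\kappa/3}$ and $L:=\exp R$. All but $O(N\exp(-R/50))$ of the odd positive integers $u\le N$ have at most $R$ distinct prime factors and satisfy $(*)$.
\end{lemma}

\begin{proof}
An integer with more than $R$ distinct prime factors has more than $2^R$ divisors. Hence there are only $O(2^{-R}N\log N)$ such integers up to $N$.

Let $d\in(1,N]$ be a product of distinct primes congruent to $1$ modulo $4$. We call $d$ \emph{poor} if there are at most $R$ primes $\ell\le L$ with $\ell\equiv1\bmod4$ and $\leg{\ell}{d}=-1$. If $u$ has at most $R$ distinct prime factors and no poor divisor, then it satisfies $(*)$. It therefore suffices to prove that
\begin{equation}\label{eq:poor}
\sum_{d\text{ poor}}\frac1d\ll\exp(-R/50).
\end{equation}

Suppose that $d\le L^{1/10}$. We choose $k$ with $4R<2^k\le8R$. There are more than $R$ reduced classes $a$ modulo $2^kd$ with $a\equiv1\bmod4$ and $\leg{a}{d}=-1$. By Linnik's theorem with the exponent of~\cite{HB}, each of them contains a prime of size $O((8Rd)^6)$, which is less than $L$. Hence $d$ is not poor.

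For larger $d$, we put $z:=L^{1/40}$. Let $\Pi$ be the number of primes $\ell\le z$ with $\ell\equiv1\bmod4$, and let $S(n)$ be the sum of $\leg{n}{\ell}$ over these primes. If $d$ is poor, then quadratic reciprocity gives
$$
S(d)\ge\Pi-2R-\log_2N\ge\Pi/2.
$$
For $\ell\ne\ell'$, the symbol $\leg{\cdot}{\ell\ell'}$ is a non-principal character of modulus at most $z^2$. Hence
$$
\sum_{n\le x}S(n)^2\le x\Pi+z^2\Pi^2.
$$
For $x\ge L^{1/10}=z^4$, the number of poor $d\le x$ is therefore at most $4x/\Pi+4z^2\le8x/\Pi$. By partial summation, the sum in~\eqref{eq:poor} is $O(\log N/\Pi)$. Since $\Pi\gg\exp(R/40)/R$, this proves~\eqref{eq:poor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal B$ be the set of positive integers $u\equiv15\bmod30$ such that $u/2^j$ is not good for some $j\in\{3,4,5,6\}$.

Let $u\in(N/3,2N/3]$ satisfy $u\equiv15\bmod30$. Suppose that $u$ is not one of the exceptions in Lemma~\ref{lem:small}, and that $u\notin\EEE_w$ for every even $w\le Z$. We claim that $u\notin\mathcal B$. Let $j\in\{3,4,5,6\}$. By Lemma~\ref{lem:complete}, there is an admissible pair $(u,w)$ with
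$$
w=2^jm^4\le2^6\exp(4R^2)\le Z.
$$
Since $u\notin\EEE_w$, there is a prime $r\equiv3\bmod4$ such that $u+wr^4$ and $u-wr^4$ are both prime. In particular $r\nmid u$. We have $M(u,wr^4)=M(u,w)$, so the pair $(u,wr^4)$ is admissible. By Theorem~\ref{thm:criterion}, the number $u/(2^jm^4r^4)$ is good, and hence so is $u/2^j$. This proves the claim.

By Lemma~\ref{lem:small} and Proposition~\ref{prop:primes}, it follows that
$$
|\mathcal B\cap(N/3,2N/3]|\ll N\exp(-R/50)+N/Z^2.
$$
Summing over dyadic intervals, we obtain
\begin{equation}\label{eq:B}
|\mathcal B\cap[1,x]|\ll x\exp(-(\log x)^{\kappa/4}).
\end{equation}

Now let $h=2^eh'\le H$ with $h'$ odd. We put $u:=15^4h'$, and choose $j\in\{3,4,5,6\}$ with $e+j\equiv0\bmod4$. Then $u/2^j$ and $h$ differ by a fourth power. Hence $u\in\mathcal B$ if $h$ is not good. There are at most $\sqrt H$ integers $h\le H$ with $2^e>\sqrt H$. By~\eqref{eq:B}, the number of the other $h\le H$ that are not good is
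$$
\ll\sum_{2^e\le\sqrt H}2^{-e}H\exp\bigl(-(\tfrac12\log H)^{\kappa/4}\bigr).
$$
The theorem follows with $c=\kappa/5$.
\end{proof}

\begin{remark}\label{rem:H}
Let $h$ be any positive integer that is not a square, and define $u$ and $j$ as in the last paragraph of the proof. By Dirichlet's theorem, $(*)$ holds for some $L$. Hence there is an admissible pair $(u,w)$ with $w=2^jm^4$. Since $u/w$ is not a square, the polynomials $wz^4+u$ and $wz^4-u$ are irreducible over $\Q$. By the computation of $\rho(p)$ above, the product of
$$
4n+3,\qquad w(4n+3)^4+u,\qquad w(4n+3)^4-u
$$
has no fixed prime divisor. Hypothesis H predicts that these three numbers are simultaneously prime for infinitely many $n$. By Theorem~\ref{thm:criterion}, a single such $n$ shows that $h$ is good.
\end{remark}

\end{document}
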